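\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\dif}{\mathrm d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\divergence}{\operatorname{div}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calU}{\mathcal U}
\newcommand{\calW}{\mathcal W}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
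\numberwithin{equation}{section}

\begin{document}

\title[Finite Element Approximation of Complexes of Finite Type]
{Local Finite Element Approximation\\of Differential Complexes of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct conforming finite element subcomplexes, over arbitrary simplicial triangulations in any dimension, for every resolution by homogeneous differential operators with constant coefficients whose first operator has a finite-dimensional kernel.
This class contains the elasticity, Hessian, divdiv, and conformal complexes.
The subcomplexes have the correct cohomology.
They admit local commuting projections that respect partial boundary conditions and are uniformly bounded in Lebesgue norms.
We deduce local error estimates and the stability of mixed methods.
We also show that the condition on the kernel is necessary.
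\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine which differential complexes have a finite element theory comparable to that of the de~Rham complex.
For resolutions by homogeneous operators with constant coefficients, the answer is a single algebraic condition.
Whenever it holds, we construct the finite element spaces together with their commuting projections.

The theory for the de~Rham complex has three parts.
There are conforming subcomplexes with the correct cohomology.
There are bounded commuting projections, which give stability~\cite{AFW1,AFW2}.
Finally, there are local error estimates, which Gawlik, Holst, and Licht~\cite{GHL} established for differential forms with partial boundary conditions.
Elasticity, plate theory, and linearized relativity are governed by other complexes.
Their analysis has become systematic through the Bernstein-Gelfand-Gelfand (BGG) construction~\cite{AH,CapHu}.
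Their conforming discretization over simplicial meshes, however, has proceeded case by case, and mostly in two or three dimensions.

We say that a resolution is of \emph{finite type} if the kernel $K$ of its first operator is finite-dimensional.
Our first result gives, for every such complex and every triangulation of a Lipschitz polyhedron in $\R^n$, a conforming subcomplex of piecewise polynomials of any degree above an explicit threshold.
Its cohomology is the simplicial cohomology with coefficients in $K$ (Theorem~\ref{thm:homotopy}).
It contains much smaller subcomplexes whose only degrees of freedom are derivatives at the vertices and one $K$-valued integral per simplex (Theorem~\ref{thm:reduced}).

Our main result is that all these subcomplexes admit local commuting projections with bounds that are uniform over shape-regular triangulations (Theorem~\ref{thm:projection}).
The bounds hold in $L^p$ for $1\le p\le\infty$, with the components scaled by powers of the mesh size if an operator has mixed orders.
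Local error estimates and stable mixed methods follow.
Conversely, suppose that the first operator has a generically injective symbol and an infinite-dimensional kernel.
Then, on generic meshes, no commuting approximation by piecewise polynomials of bounded degree converges (Theorem~\ref{thm:necessity}).

Two obstacles have to be overcome.
The first is the exactness of the bubble spaces, which is usually the hardest step for an individual complex.
We do not analyze these spaces directly.
Instead we filter the polynomials that vanish along a simplex by their order of vanishing, and each layer turns out to be exact.
The second obstacle is that general operators do not commute with pullbacks, so the usual smoothing with variable radius is unavailable.
We smooth only the $K$-valued integrals and recover the remaining degrees of freedom from a local chain homotopy.

The generality has a price.
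The polynomial degree grows exponentially with $n$, and in two and three dimensions the known elements for particular complexes have lower degree.
Our spaces have additional continuity at lower-dimensional simplices, so we obtain estimates of Cl\'ement type but no broken Bramble-Hilbert lemma.
Essential boundary conditions are imposed in a strong form.
This does not affect stability or convergence, but it limits the rate near that boundary part (Remark~\ref{rem:boundary}).

\medskip

We now review the related literature.
For the de~Rham complex, bounded commuting projections were constructed by smoothing in~\cite{AFW1,CW}, and with partial boundary conditions by Licht~\cite{Licht}.
Local ones are due to Falk and Winther~\cite{FW} and to Arnold and Guzm\'an~\cite{AG}.
Sch\"oberl~\cite{Schoberl} obtained commuting quasi-interpolants by averaging over displaced vertices; see also~\cite{DH}.
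We borrow that device in Section~\ref{sec:regularizing}.

Arnold and Winther~\cite{AW} discretized the plane elasticity complex.
Smooth de~Rham complexes were given by Falk and Neilan~\cite{FN}, Neilan~\cite{Neilan}, and Chen and Huang~\cite{CHStokes}, and on Alfeld splits in any dimension by Fu, Guzm\'an, and Neilan~\cite{FGN}.
In three dimensions there are conforming elasticity, Hessian, and divdiv complexes~\cite{CHBGG,CGGH}, as well as conformal complexes~\cite{HLS,Huang}.
Local bounded commuting projections are known in particular cases; see~\cite{HLL} and the recent work of Brubeck, Liang, and Parker~\cite{BLP}.
In arbitrary dimension, Bonizzoni, Hu, Kanschat, and Sap~\cite{BHKS} treat a family of BGG complexes on tensor product grids.
The simplicial elements for form-valued forms in~\cite{HuLin,BKG} are in general not conforming.
To our knowledge, no conforming simplicial construction covers all BGG complexes, or even the whole elasticity complex in dimension four.

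Component by component, our spaces are the smooth scalar elements of Hu, Lin, and Wu~\cite{HLW}, and Lemma~\ref{lem:extension} is their extension property.
The doubling conditions responsible for the high degree are known to be necessary for scalar elements of this kind~\cite{HLWY}.
We organize the spaces as a finite element system in the sense of Christiansen~\cite{CMO}.
Cochains with coefficients in $K$ were used for the elasticity complex by Christiansen and Hu~\cite{ChrHu}, and minimal subsystems were studied by Christiansen and Gillette~\cite{CG}.

\medskip

Sections~\ref{sec:triangulations} and~\ref{sec:background} introduce the triangulations and the complexes.
Section~\ref{sec:spaces} defines the finite element spaces and proves their local exactness.
Section~\ref{sec:dof} treats their cohomology and the reduced elements.
In Section~\ref{sec:regularizing} we regularize the degrees of freedom, and in Section~\ref{sec:projections} we construct the projections.
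Section~\ref{sec:necessity} contains the converse, and Section~\ref{sec:applications} gives applications.

\section{Triangulations}\label{sec:triangulations}

We first fix the geometric setting.

\begin{assumption}
Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded connected Lipschitz polyhedron.
Let $\calT$ be a finite simplicial complex, with oriented simplices, that triangulates $\overline\Omega$.
Let $\Gamma\subseteq\partial\Omega$ be relatively open, and put $\Sigma:=\partial\Omega\setminus\Gamma$.
We assume that $\overline\Gamma$ and $\Sigma$ are unions of $(n-1)$-simplices of $\calT$, and that $\overline\Gamma$ is a topological manifold with boundary $\overline\Gamma\cap\Sigma$.
The cases $\Gamma=\emptyset$ and $\Gamma=\partial\Omega$ are included.
The subcomplex that triangulates $\overline\Gamma$ is denoted by $\calU$.
\end{assumption}

Simplices of dimension $n$ and $n-1$ are called cells and facets.
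We write $x_S$ for the barycenter of $S\in\calT$ and $h_S$ for its diameter.
For a vertex, $h_S$ is the length of the shortest adjacent edge.
The shape measure $\mu(\calT)$ is the maximum of $h_T^n/\vol(T)$ over the cells.
Since $\overline\Omega$ is a manifold with boundary, the cells around any simplex are connected through facets.
Hence $\mu(\calT)$ bounds the number of simplices that meet a given one, and the ratios $h_S/h_{S'}$ of intersecting simplices.
For a cell $T$ we set $U_T^0:=T$, and we let $U_T^{j+1}$ be the union of the cells that meet $U_T^j$.

We use two standard properties of bounded Lipschitz domains.
First, the Euclidean distance in $\overline\Omega$ is comparable to the length of shortest paths in $\overline\Omega$.
Second, there are a continuous vector field $\nu$ on $\overline\Omega$ and a number $c_\Omega>0$ such that
\begin{equation}\label{eq:cone}
 x+tz\notin\Omega
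 \quad\text{whenever}\quad
 x\in\partial\Omega,\quad 0\le t\le c_\Omega,\quad |z-\nu(x)|\le 2c_\Omega .
\end{equation}
One obtains $\nu$ by joining the outward directions of the graph charts with a partition of unity.

For a vector space $K$ and a subcomplex $\calS\subseteq\calT$, we write $\calC^k(\calS)$ for the $K$-valued simplicial $k$-cochains on $\calS$ and $\delta$ for the coboundary.
The cochains on $\calT$ that vanish on $\calU$ form the complex $\calC(\calT,\calU)$.
A simplex $S$ and its boundary $\partial S$ are also regarded as subcomplexes.

\section{Background in Algebra and Analysis}\label{sec:background}

Let $E^0,\dots,E^L$ be finite-dimensional Euclidean spaces, and let $E^k=0$ for all other $k$.
Each has an orthonormal basis $(e_i)$, and each basis vector has a \emph{weight} $w_i\in\mathbb N_0$.
We consider differential operators
\[
 D^k:C^\infty(\R^n;E^k)\to C^\infty(\R^n;E^{k+1}),
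 \qquad
 (D^ku)_i=\sum_j D_{ij}(\partial)u_j,
 \qquad
 D^{k+1}D^k=0 .
\]
Here $D_{ij}$ is a homogeneous polynomial of degree $w_i-w_j$, and it is zero if $w_i<w_j$.
We usually omit the index $k$.
The complex is \emph{pure} if all basis vectors of each $E^k$ have the same weight $w^k$.
In that case $D^k$ is homogeneous of order $w^{k+1}-w^k$.

The \emph{weighted order} of a derivative $\partial^\alpha u_i$ and the \emph{weighted degree} of a monomial $x^\alpha e_i$ are both defined as $|\alpha|+w_i$.
Let $\calQ_j$ be the span of the monomials of weighted degree $j$.
We set $\calP_r:=\bigoplus_{j\le r}\calQ_j$ and $\calP:=\bigoplus_j\calQ_j$.
A superscript $k$ indicates values in $E^k$.
The operator $D$ maps $\calQ_j$ into itself.
It commutes with the translations and the weighted dilations
\[
 (\tau_yu)(x):=u(x-y),\qquad (\mathsf s_hu)_i(x):=h^{w_i}u_i(hx).
\]

\begin{definition}
The complex is a \emph{resolution} if $(\calP,D)$ is exact at $\calP^k$ for all $k\ge1$.
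A resolution is of \emph{finite type} if $K:=\{q\in\calP^0\mid Dq=0\}$ is finite-dimensional.
We then let $\kappa\ge0$ be minimal with $K\subseteq\calP_\kappa$, and we set
\[
 m:=\max\{\kappa+n,\ \max\nolimits_i w_i\}.
\]
\end{definition}

Except in Section~\ref{sec:necessity}, the complex is of finite type.
Thus $\calQ_j$ is \emph{acyclic} for $j>\kappa$, by which we mean that all its cohomology vanishes.

\begin{remark}\label{rem:examples}
A complex that is locally exact on smooth functions for $k\ge1$ is a resolution, as one sees by taking homogeneous Taylor terms of a potential.
Hence the BGG complexes of flat projective geometry, and of flat conformal geometry with $n\ge3$, are of finite type~\cite{CSS,AH,CapHu}.
The de~Rham complex has $\kappa=0$.
The Hessian, elasticity (Calabi), and divdiv complexes have $\kappa=1$.
The complex of the conformal Killing operator has $\kappa=2$.
These five are pure, with $m=\kappa+n$.

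More generally, \emph{every} homogeneous operator $D^0$ with a finite-dimensional polynomial kernel begins a complex of finite type.
By Hilbert's syzygy theorem, its transposed symbol extends to a finite graded free resolution over $\R[\xi]$.
The graded dual of that resolution is $(\calP,D)$, and the weights are the degrees of the generators.
\end{remark}

Let $\bar u$ denote the extension of a function on $\Omega$ by zero.
For $p\in[1,\infty]$ we define $\calW^pE^k(\Omega,\Gamma)$ as the space of those $u\in L^p(\Omega;E^k)$ for which $Du\in L^p(\Omega;E^{k+1})$ and
\[
 D\bar u=\overline{Du}\quad\text{in the sense of distributions on }\R^n\setminus\Sigma .
\]
This is the usual weak form of homogeneous boundary conditions along $\Gamma$.
These spaces form a complex under $D$.

We need two algebraic facts.
The first concerns polynomials in fewer variables.

\begin{lemma}\label{lem:normal}
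Let $(x',x'')\in\R^d\times\R^{n-d}$ be any Cartesian coordinates.
Let $\calN_j$ be the complex of those polynomials in $x''$ alone that are homogeneous of weighted degree $j$.
Then $\calN_j$ is acyclic for $j>\kappa+d$.
\end{lemma}

\begin{proof}
We write $\calN_j^{(d)}$ and use induction over $d$.
For $d=0$ the claim is the acyclicity of $\calQ_j$, which does not depend on the origin because $D$ commutes with translations.
For $d\ge1$ we have the short exact sequence of complexes
\[
 0\longrightarrow\calN^{(d)}_j\longrightarrow\calN^{(d-1)}_j
 \xrightarrow{\ \partial/\partial x'_d\ }\calN^{(d-1)}_{j-1}\longrightarrow0 .
\]
If $j>\kappa+d$, then the last two complexes are acyclic, and hence so is the first.
\end{proof}

The second fact is a comparison with the $K$-valued de~Rham complex, of the kind that underlies the BGG construction~\cite{CSS}.
We include a proof because we need the orders of the operators.

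\begin{lemma}\label{lem:psi}
There are linear differential operators $\Psi^k$ with polynomial coefficients, mapping $E^k$-valued functions to $K$-valued $k$-forms on $\R^n$, with the following properties.
\begin{enumerate}
\item $\dif\Psi^k=\Psi^{k+1}D$.
\item For $q\in K$, the function $\Psi^0q$ is constant with value $q$.
\item $\Psi^k$ involves only derivatives of weighted order at most $\kappa+k$.
\item For every oriented $k$-simplex $S$,
\[
 \int_S\Psi\tau_yu=\tau_y\int_{S-y}\Psi u,
 \qquad
 \int_S\Psi\mathsf s_hu=\mathsf s_h\int_{hS}\Psi u .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We construct linear maps $\ell_k:\calP^k\to\Lambda^k\otimes K$ that send $\calQ^k_j$ into $\Lambda^k\otimes(K\cap\calQ_{j-k})$ for all $j$.
Such a map vanishes on $\calQ_j^k$ for $j>\kappa+k$.
It therefore acts on smooth functions through their Taylor expansions at the origin, and we define
\[
 (\Psi^ku)(y):=\tau_y\,\ell_k(\tau_{-y}u).
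\]
Here $\tau_y$ acts on the factor $K$.
This operator satisfies (3).
It also satisfies (4), by its definition and because $\ell_k\mathsf s_h=h^k\mathsf s_h\ell_k$.

Let $\ell_0$ be any projection onto $K$ that preserves the weighted degree.
Then (2) holds.
Suppose that $\ell_0,\dots,\ell_k$ have been constructed and that $\dif\Psi^{k-1}=\Psi^kD$ if $k\ge1$.
The map
\[
 u\mapsto(\dif\Psi^ku)(0)=\sum_{l=1}^n\dif x_l\wedge(\ell_k\partial_lu-\partial_l\ell_ku)
\]
sends $\calQ^k_j$ into $\Lambda^{k+1}\otimes(K\cap\calQ_{j-k-1})$.
It vanishes on the kernel of $D$ in $\calP^k$.
For $k=0$ this follows from (2).
For $k\ge1$, an element of the kernel has the form $Du'$, and $\dif\Psi^kDu'=\dif\dif\Psi^{k-1}u'=0$.
Hence the map factors on each $\calQ_j^k$ as $\ell_{k+1}D$, with $\ell_{k+1}$ of the required form.
This is (1) at the origin, and translation gives (1) everywhere.
\end{proof}

\section{Finite Element Spaces over Triangulations}\label{sec:spaces}

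The spaces depend on a polynomial degree and on one order of continuity for each simplex dimension.

\begin{assumption}\label{ass:degree}
We fix integers $\rho_0,\dots,\rho_{n-1}$ and $r$ with
\begin{equation}\label{eq:degrees}
 \rho_{n-1}\ge m-1,\qquad
 \rho_{d-1}\ge2\rho_d\quad(1\le d\le n-1),\qquad
 r\ge2\rho_0+1 .
\end{equation}
This is possible for every $r\ge2^n(m-1)+1$.
We write $\rho_S:=\rho_{\dim S}$.
From now on, $C$ and $c$ denote positive constants that depend only on the complex, $r$, $\Omega$, $\mu(\calT)$, and the exponent $p$ where one occurs.
\end{assumption}

For a cell $T$ we set $I(T):=0$.
For any other $S\in\calT$, we let $I(S)$ consist of those $u\in\calP_r$ such that, for every subsimplex $F\subseteq S$, all derivatives of $u$ of weighted order at most $\rho_F$ vanish on $F$.
A derivative of $Du$ is a combination of derivatives of $u$ of the same weighted order.
So $I(S)$ is a subcomplex, and we may define the complex
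\[
 A(S):=\calP_r/I(S).
\]
For $F\subseteq S$ we have $I(S)\subseteq I(F)$, which gives a \emph{trace} $A(S)\to A(F)$.
For a subcomplex $\calS\subseteq\calT$, let $A(\calS)$ be the complex of families $v=(v_S)_{S\in\calS}$, with $v_S\in A(S)$, that are compatible with the traces.
We set $A(\emptyset)=0$.
Our finite element complex is
\[
 V(\calT,\calU):=\{v\in A(\calT)\mid v_F=0\text{ for all }F\in\calU\}.
\]
Thus $v\in V^k(\calT,\calU)$ belongs to $\calP_r^k$ on each cell.
On every other simplex $F$, its derivatives of weighted order at most $\rho_F$ are single-valued, and they vanish if $F\in\calU$.
The conditions on the facets imply
\begin{equation}\label{eq:conforming}
 \bar v_i\in W^{\rho_{n-1}+1-w_i,\infty}_{\mathrm{loc}}(\R^n\setminus\Sigma).
\end{equation}
Since $\rho_{n-1}+1\ge m$, the distributional derivative $D\bar v$ on $\R^n\setminus\Sigma$ is the piecewise one.
Hence $V(\calT,\calU)$ is a subcomplex of $\calW^\infty E(\Omega,\Gamma)$.

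The next lemma shows that these spaces have degrees of freedom attached to the simplices.
It is a form of the lattice decomposition in~\cite{HLW,CHStokes}.

\begin{lemma}\label{lem:extension}
For every $S\in\calT$, the trace $A(S)\to A(\partial S)$ is onto.
The dimensions of $A^k(S)$ and $A^k(\partial S)$ depend only on $k$ and $\dim S$.
Every element of $A(\calS)$, for any subcomplex $\calS\subseteq\calT$, extends to an element of $A(\calT)$.
\end{lemma}

\begin{proof}
It suffices to treat one component, of weight $w$.
Let $T\supseteq S$ be a cell with barycentric coordinates $\lambda_a$.
The monomials $\lambda^\alpha$ with $|\alpha|=r-w$ are a basis of the polynomials of degree at most $r-w$.
For $F\subseteq T$ put $|\alpha|_F:=\sum_{a\notin F}\alpha_a$.
The polynomials whose derivatives of order at most $j$ vanish on a proper subsimplex $F$ are spanned by the $\lambda^\alpha$ with $|\alpha|_F>j$.

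Call $F$ \emph{close} to $\alpha$ if $F=T$ or $|\alpha|_F\le\rho_F-w$.
Then $I(S)$ is spanned by those $\lambda^\alpha$ for which no subsimplex of $S$ is close to $\alpha$.
Suppose that $F$ and $F'$ are close to $\alpha$ and that neither contains the other.
If they were disjoint, we would have
\[
 r-w\le|\alpha|_F+|\alpha|_{F'}\le2\rho_0-2w,
\]
contrary to \eqref{eq:degrees}.
So $F\cap F'$ is a simplex of lower dimension than both, and
\[
 |\alpha|_{F\cap F'}\le|\alpha|_F+|\alpha|_{F'}\le\rho_F+\rho_{F'}-2w\le\rho_{F\cap F'}-w .
\]
It follows that there is a least simplex $F(\alpha)$ close to $\alpha$.

Consequently, the classes of the $\lambda^\alpha$ with $F(\alpha)\subseteq S$ form a basis of $A(S)$, and traces act by deleting coefficients.
An element of $A(\partial S)$ amounts to one coefficient for each $\alpha$ with $F(\alpha)\subsetneq S$.
This proves the first two claims.
The third follows by extending to one simplex at a time, in order of increasing dimension.
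\end{proof}

The following result is the key to the construction.

\begin{theorem}[Local Exactness]\label{thm:local}
For every $S\in\calT$, the sequence
\[
 0\longrightarrow K\longrightarrow A^0(S)\xrightarrow{\ D\ }A^1(S)\xrightarrow{\ D\ }\cdots\xrightarrow{\ D\ }A^L(S)\longrightarrow0
\]
is exact.
\end{theorem}

\begin{proof}
The corresponding sequence for $\calP_r$ is exact because $r\ge\kappa$.
So it suffices to show that $I(S)$ is acyclic when $d:=\dim S<n$.
Choose Cartesian coordinates $(x',x'')\in\R^d\times\R^{n-d}$ with $S\subset\{x''=0\}$.
Every $u\in\calP_r$ is uniquely a sum of terms $c_{\beta,i}(x')\,(x'')^\beta e_i$.
We call $j=|\beta|+w_i$ the \emph{level} of such a term.
The coefficient $c_{\beta,i}$ has degree at most $r-j$, and
\[
 \partial_{x'}^\gamma\partial_{x''}^\beta u_i=\beta!\,\partial_{x'}^\gamma c_{\beta,i}
 \quad\text{on }\{x''=0\}.
\]
This derivative has weighted order $|\gamma|+j$.

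Let $\calB_j$ be the space of scalar polynomials in $x'$ of degree at most $r-j$ whose derivatives of order at most $\rho_F-j$ vanish on $F$, for every $F\subsetneq S$.
Then $u\in I(S)$ if and only if all terms of level at most $\rho_S$ vanish and all coefficients of level $j>\rho_S$ belong to $\calB_j$.
The space $\calB_j$ depends neither on $\beta$ and $i$ nor on the position $k$ in the complex.
With $\calN_j$ as in Lemma~\ref{lem:normal}, we thus have a decomposition of vector spaces
\[
 I(S)=\bigoplus_{j=\rho_S+1}^{r}\calB_j\otimes\calN_j .
\]
By homogeneity, a term of $D$ that contains exactly $l$ derivatives with respect to $x'$ raises the level by $l$.
Hence the summands of level at least $j$ form a subcomplex $I_j$ of $I(S)$, and $I_j/I_{j+1}$ is the complex $\calB_j\otimes\calN_j$ with differential $\Id\otimes D$.
Here $j>\rho_S\ge\kappa+n-1\ge\kappa+d$, so this quotient is acyclic by Lemma~\ref{lem:normal}.
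Descending induction from $I_{r+1}=0$ shows that $I(S)$ is acyclic.
\end{proof}

\section{Degrees of Freedom and Cohomology}\label{sec:dof}

We now compare the finite element complex with the simplicial cochains.
For $v\in A^k(S)$ and a $k$-simplex $F\subseteq S$, we define
\[
 (\Phi v)(F):=\int_F\Psi^kv\in K .
\]
This does not depend on the representative of $v$, because $\kappa+k\le\rho_k$ when $k<n$.
By Lemma~\ref{lem:psi} and Stokes' theorem, $\Phi:A(S)\to\calC(S)$ satisfies $\Phi D=\delta\Phi$.

A family of linear maps indexed by $S\in\calT$, such as $\Phi$, is called \emph{cellwise} if it commutes with the traces and with the restriction of cochains.
Such a family acts on every subcomplex and preserves vanishing on $\calU$.
Its value on a cell depends only on the argument on that cell.
We equip $\calP_r$ with the Euclidean norms
\[
 \|q\|_S^2:=h_S^{-n}\sum_i h_S^{2w_i}\int_{B(x_S,h_S)}q_i^2 ,
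\]
where $B(x,h)$ is the ball of radius $h$ about $x$.
They induce Euclidean norms on $K$, on $A(S)$, and on $\calC(S)$.
A cellwise operator is \emph{bounded} if its norms are at most $C$ for all $S$.

\begin{theorem}\label{thm:homotopy}
There are bounded cellwise operators $W:\calC^k(S)\to A^k(S)$ and $G:A^k(S)\to A^{k-1}(S)$ such that
\begin{equation}\label{eq:homotopy}
 DW=W\delta,\qquad \Phi W=\Id,\qquad \Phi G=0,\qquad \Id-W\Phi=DG+GD .
\end{equation}
In particular, $\Phi$ induces isomorphisms
\[
 H^k\bigl(V(\calT,\calU)\bigr)\simeq H^k(\overline\Omega,\overline\Gamma;\R)\otimes K .
\]
\end{theorem}

\begin{proof}
We use induction over $\dim S$ and assume that $W$ and $G$ have been constructed on $\partial S$.
There is nothing to assume if $S$ is a vertex.

By \eqref{eq:homotopy}, the map $\Phi:A(\partial S)\to\calC(\partial S)$ is an isomorphism on cohomology.
So is $\Phi:A(S)\to\calC(S)$, by Theorem~\ref{thm:local} and Lemma~\ref{lem:psi}(2).
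Let $\mathring A(S)$ be the kernel of the trace $A(S)\to A(\partial S)$.
Lemma~\ref{lem:extension} and the five lemma show that
\[
 \Phi:\mathring A(S)\to\calC(S,\partial S)
\]
is an isomorphism on cohomology.
The target is one copy of $K$, placed in degree $\dim S$.
Hence this map is onto, and its kernel $Z$ is acyclic.
Consider
\begin{gather*}
 Y:=\{(a,\phi)\in A(\partial S)\times\calC(S)\mid \Phi a=\phi|_{\partial S}\},
 \\
 \Theta:A(S)\to Y,\qquad \Theta v:=(v|_{\partial S},\Phi v).
\end{gather*}
The cochain map $\Theta$ has kernel $Z$.
It is onto: we first extend $a$, and then correct the value of the cochain on $S$ by an element of $\mathring A(S)$.

Next we choose a projection $P_Z$ of $A(S)$ onto $Z$.
For a vertex we take the orthogonal one.
Otherwise, $\calP_{\rho_0}$ embeds into $A(S)$ and meets $Z$ trivially, because its elements are determined by their traces at a vertex.
We then project along $\calP_{\rho_0}\oplus(\calP_{\rho_0}+Z)^\perp$.
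Let $D_Z^+$ be the Moore-Penrose inverse of $D$ on $Z$, and put $b:=D_Z^+P_Z$.
Since $Z$ is acyclic, $Db+bD$ is the identity on $Z$.
So there is a unique map $X:Y\to A(S)$ with
\begin{equation}\label{eq:X}
 X\Theta=\Id-Db-bD .
\end{equation}
It is a cochain map, and $\Theta X=\Id$ because $b$ takes values in the subcomplex $Z$.
Since $b$ vanishes on the subcomplex $\calP_{\rho_0}$ when $\dim S\ge1$, we also have
\begin{equation}\label{eq:reproduce}
 X\Theta q=q,\qquad q\in\calP_{\rho_0},\quad \dim S\ge1 .
\end{equation}

We define
\[
 W\phi:=X\bigl(W(\phi|_{\partial S}),\phi\bigr),
 \qquad
 Gv:=X\bigl(G(v|_{\partial S}),0\bigr)+bv .
\]
The arguments of $X$ lie in $Y$ by the induction hypothesis.
Applying $\Theta$ shows that $W$ and $G$ commute with the traces and that $\Phi W=\Id$ and $\Phi G=0$.
Clearly $DW=W\delta$.
Finally, the induction hypothesis and \eqref{eq:X} give
\[
 DGv+GDv
 =X\bigl(v|_{\partial S}-W\Phi(v|_{\partial S}),0\bigr)+v-X(v|_{\partial S},\Phi v)
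 =v-W\Phi v .
\]

It remains to bound these operators.
Let $T\supseteq S$ be a cell.
The construction uses only the vertices of $T$ and the numbers $h_F$ for $F\subseteq S$.
The space $I(S)$ has a basis that depends continuously on the vertices, by the proof of Lemma~\ref{lem:extension}.
Everything else is obtained from kernels, sums, orthogonal complements, and Moore-Penrose inverses.
All the dimensions and ranks involved are independent of the geometry.
For $A(S)$ and $A(\partial S)$ this is Lemma~\ref{lem:extension}.
It follows for $Y$ and $Z$ because $\Theta$ is onto, and for $D$ on $Z$ because $Z$ is acyclic.
Hence $X$, $b$, $W$, and $G$ depend continuously on the data.
By Lemma~\ref{lem:psi}(4), the construction and the norms are invariant under translations and weighted dilations.
After we normalize to $x_T=0$ and $h_T=1$, the data lie in a compact set determined by $\mu(\calT)$.
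This gives the bounds.
\end{proof}

The high polynomial degree does not force a large number of unknowns.

\begin{theorem}[Reduced Elements]\label{thm:reduced}
Let $\kappa\le s\le\rho_0$.
There is a bounded cellwise projection $R$ that commutes with $D$, satisfies $\Phi R=\Phi$, and fixes $\calP_s$ on every cell.
The subcomplex $V_s(\calT,\calU):=R\,V(\calT,\calU)$ has the same cohomology as $V(\calT,\calU)$.
The following degrees of freedom are unisolvent for $V_s^k(\calT,\calU)$:
\begin{enumerate}
\item the derivatives of weighted order at most $s$ at the vertices outside $\calU$;
\item if $k\ge1$, the integrals $\int_S\Psi v\in K$ over the $k$-simplices $S\notin\calU$.
\end{enumerate}
\end{theorem}

\begin{proof}
At a vertex, let $R$ truncate the Taylor polynomial at weighted degree $s$.
This commutes with $D$, and $\Phi R=\Phi$ because $s\ge\kappa$.
On the other simplices we define inductively
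\[
 Rv:=X\bigl(R(v|_{\partial S}),\Phi v\bigr).
\]
Then $R$ is a bounded cellwise cochain map with $\Phi R=\Phi$, and it fixes $\calP_s$ by \eqref{eq:reproduce}.
By induction, $Rv$ depends only on the listed degrees of freedom of $v$, and it has the same ones as $v$.
Hence $R^2=R$.
These degrees of freedom can be prescribed arbitrarily because each $\Theta$ is onto.
Finally, $\Phi$ is injective on the cohomology of the direct summand $V_s(\calT,\calU)$, and it is surjective because $\Phi RW=\Id$.
\end{proof}

\section{Regularizing the Degrees of Freedom}\label{sec:regularizing}

The functionals in $\Phi$ involve traces of derivatives.
In this section we replace them by functionals that are defined on integrable functions and differ from $\Phi$ by a local homotopy.
For a cell $T$ we use the scaled norms
\[
 \|u\|_{p,T,j}:=\sum_i h_T^{w_i}\|u_i\|_{L^p(U_T^j)} .
\]

\begin{theorem}\label{thm:regularized}
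There are linear maps
\[
 \widetilde\Phi:L^1(\Omega;E^k)\to\calC^k(\calT,\calU),
 \qquad
 H:V^k(\calT,\calU)\to\calC^{k-1}(\calT,\calU)
\]
such that
\begin{align}
 \widetilde\Phi Du&=\delta\widetilde\Phi u, && u\in\calW^1E^k(\Omega,\Gamma),\label{eq:reg:commute}\\
 \Phi v-\widetilde\Phi v&=\delta Hv+HDv, && v\in V^k(\calT,\calU).\label{eq:reg:homotopy}
\end{align}
For every cell $T$ and every $S\subseteq T$ of the appropriate dimension,
\begin{equation}\label{eq:reg:bounds}
 \|(\widetilde\Phi u)(S)\|_S\le Ch_T^{-n}\|u\|_{1,T,1},
 \qquad
 \|(Hv)(S)\|_S\le Ch_T^{-n}\|v\|_{1,T,1}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: moving the chains away from $\Sigma$.}
For $S\in\calT$ let $M:=\overline\Gamma$ if $S\in\calU$, and $M:=\overline\Omega$ otherwise.
Let $O(S)$ be the set of points of $M$ at which the hat function of some vertex of $S$ is positive.
This set is open in $M$ and deformation retracts linearly onto $S$, so it is contractible.
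It is a manifold with boundary, and $O(S)\setminus\Sigma$ arises from it by removing a closed part of that boundary.
A manifold with boundary is homotopy equivalent to its interior, by the collar theorem.
Hence $O(S)\setminus\Sigma$ is contractible too.

Let $\calT'$ be the barycentric subdivision of $\calT$.
Let $N(S)$ and $N_0(S)$ be the full subcomplexes of $\calT'$ spanned by the vertices in $O(S)$ and in $O(S)\setminus\Sigma$, respectively.
These two sets are complements in $M$ of subcomplexes of $\calT$.
They therefore deformation retract onto $N(S)$ and $N_0(S)$; see~\cite[Lemma~70.1]{Munkres}.
So both complexes are contractible.
Both increase with $S$, and $N(S)$ contains the subdivision $\sd S$.

The acyclic carrier theorem~\cite[\S13]{Munkres} now gives a chain map $f$ and a chain homotopy $g$, from real chains on $\calT$ to real chains on $\calT'$, with
\[
 \sd-f=\partial g+g\partial .
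\]
Here $fS$ is supported in $N_0(S)$ and $gS$ is supported in $N(S)$.
Each step of that construction solves a linear system for the boundary matrix of a complex with at most $C$ simplices.
There are only finitely many such matrices.
Choosing solutions of minimal norm, we obtain coefficients bounded by $C$.

Consider the piecewise affine function on $\calT'$ that equals $1$ at the vertices of $N_0(S)$ and $0$ at all other vertices.
It equals $1$ on $N_0(S)$, and it vanishes on $\Sigma$ and on all cells disjoint from $S$.
Its gradient is bounded by $C/h_S$.
Since path length and distance are comparable in $\overline\Omega$, it follows that
\begin{equation}\label{eq:distance}
 N_0(S)\text{ has distance at least $ch_S$ from $\Sigma$ and from the cells disjoint from $S$.}
\end{equation}

\emph{Step 2: averaging.}
We subdivide $\calT'$ barycentrically a fixed number of times, depending only on $\Omega$, so that $\nu$ oscillates by at most $c_\Omega$ on each simplex.
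We regard $fS$ as a chain of this subdivision, and we order its vertices.
For a vertex $a$ let $h_a:=h_F$, where $F\in\calT$ contains $a$ in its relative interior.
Define
\[
 y_a:=a+\epsilon h_a\bigl(\nu(a)+c_\Omega z_a\bigr),
\]
where the $z_a$ are independent random points with a fixed smooth density supported in the unit ball.
We write $\mathbb E$ for the expectation.
On ordered simplices we set
\begin{align*}
 \beta[a_0,\dots,a_k]&:=[y_{a_0},\dots,y_{a_k}],\\
 \gamma[a_0,\dots,a_k]&:=\sum_{l=0}^k(-1)^l[a_0,\dots,a_l,y_{a_l},\dots,y_{a_k}].
\end{align*}
These are affine singular chains, and $\beta-\Id=\partial\gamma+\gamma\partial$ is the usual prism identity.

Every point of $\beta fS$ or $\gamma fS$ has the form $x+tz$ with $x\in N_0(S)$, $0\le t\le C\epsilon h_S$, and $|z-\nu(x)|\le2c_\Omega$.
By \eqref{eq:cone} and \eqref{eq:distance}, we can fix $\epsilon\ge c$ so that all these chains lie in a compact set $\Xi_S$ with the following properties.
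It is disjoint from $\Sigma$ and from the cells disjoint from $S$.
If $S\in\calU$, then it is disjoint from $\Omega$.

For a smooth $k$-form $\omega$, we have
\[
 \mathbb E\int_{[y_0,\dots,y_k]}\omega
 =\int\mathbb E\,\Bigl[\omega\Bigl(\sum_lt_ly_l\Bigr)(y_1-y_0,\dots,y_k-y_0)\Bigr]\,\dif t,
\]
where $t$ ranges over the standard simplex.
For each $t$ choose $l$ with $t_l\ge1/(k+1)$, and replace the integration variable $y_l$ by $\sum_jt_jy_j$.
This shows that the functional is integration against a smooth function.
When $h_S$ is comparable to $1$, each derivative of that function is uniformly bounded.
We apply this to $\omega=\Psi u$ and integrate by parts.
The result is a smooth function $\zeta_S$, supported in $\Xi_S$ and with values in the linear maps $E^k\to K$, such that
\begin{equation}\label{eq:zeta}
 \mathbb E\int_{\beta fS}\Psi u=\int_{\R^n}\zeta_S\,u,
 \qquad u\in C^\infty(\R^n;E^k).
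\end{equation}

We define $(\widetilde\Phi u)(S):=\int_\Omega\zeta_Su$, which vanishes for $S\in\calU$.
Stokes' theorem gives $\int\zeta_SDu=\int\zeta_{\partial S}u$ for smooth $u$, where $\zeta$ is extended linearly to chains.
This identity carries over to distributions on $\R^n\setminus\Sigma$.
Applied to $\bar u$, it is \eqref{eq:reg:commute}.

\emph{Step 3: the homotopy.}
Let $v\in V^k(\calT,\calU)$.
By \eqref{eq:conforming} and Lemma~\ref{lem:psi}(3), the distribution $\Psi\bar v$ on $\R^n\setminus\Sigma$ is a bounded piecewise polynomial form.
If $k<n$, then it is continuous there, and $\Psi v$ is continuous on $\overline\Omega$ and vanishes on $\overline\Gamma$.
Moreover, $\dif\Psi\bar v=\Psi\overline{Dv}$.
By mollification, \eqref{eq:zeta} holds for $\bar v$, and Stokes' theorem holds for $\Psi\bar v$ on affine simplices in $\R^n\setminus\Sigma$.
On the simplices of $\calT'$, Stokes' theorem holds for $\Psi v$ because each of them lies in a cell.
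For a $(k-1)$-simplex $S$ we define
\[
 (Hv)(S):=\int_{gS}\Psi v-\mathbb E\int_{\gamma fS}\Psi\bar v .
\]
If $S\in\calU$, then $gS$ lies in $\overline\Gamma$ and $\gamma fS$ lies outside $\Omega$, so both terms vanish.
For a $k$-simplex $S$ we obtain
\begin{align*}
 (\Phi v-\widetilde\Phi v)(S)
 &=\int_{(\sd-f)S}\Psi v-\mathbb E\int_{(\beta-\Id)fS}\Psi\bar v\\
 &=\int_{(\partial g+g\partial)S}\Psi v-\mathbb E\int_{(\partial\gamma+\gamma\partial)fS}\Psi\bar v
 =(HDv)(S)+(Hv)(\partial S).
\end{align*}
This is \eqref{eq:reg:homotopy}.

To prove \eqref{eq:reg:bounds}, we use Lemma~\ref{lem:psi}(4) to normalize to $x_T=0$ and $h_T=1$.
Then $|\zeta_S|\le C$, and the chains $gS$ and $\gamma fS$ have mass at most $C$.
Their supports meet $\overline\Omega$ only within $U_T^1$.
The first bound follows directly, and the second follows from inverse inequalities on the cells of $U_T^1$.
\end{proof}

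\section{Commuting Projections and Local Approximation Theory}\label{sec:projections}

We begin with a projection of Cl\'ement type, which does not commute with $D$.
Its functionals are smooth enough to absorb one application of $D$.

\begin{lemma}\label{lem:clement}
There is a linear projection $J$ of $L^1(\Omega;E^k)$ onto $V^k(\calT,\calU)$ that extends to distributions on $\Omega$ and satisfies, for every cell $T$,
\[
 \|Ju\|_{\infty,T,0}+\|JDu\|_{\infty,T,0}\le Ch_T^{-n}\|u\|_{1,T,1},
 \qquad u\in L^1(\Omega;E^k).
\]
\end{lemma}

\begin{proof}
For each cell $T$, let $\Pi_T$ be the least squares projection onto $\calP_r$ with respect to a smooth nonnegative weight.
We take for this weight a fixed bump function, scaled to have compact support in the open inscribed ball of $T$.
Then $\Pi_T$ acts on distributions, and integration by parts gives
\[
 \|\Pi_Tu\|_T+\|\Pi_TDu\|_T\le Ch_T^{-n}\|u\|_{1,T,0}.
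\]
Choose a cell $T_S\supseteq S$ for every $S\in\calT$.
We define $(Ju)_S$ in order of increasing dimension.
For $S\in\calU$ it is zero.
Otherwise it is the element of $A(S)$ nearest to the class of $\Pi_{T_S}u$ among those with the trace already defined on $\partial S$.
This element exists by Lemma~\ref{lem:extension} and depends linearly on $u$.
Induction shows that $Jv=v$ for $v\in V(\calT,\calU)$.
The bound follows from the compactness argument in the proof of Theorem~\ref{thm:homotopy}.
\end{proof}

We can now prove the main result.
In the rest of this section, $V$ is either $V(\calT,\calU)$, in which case we put $s:=r$, or one of the reduced complexes $V_s(\calT,\calU)$.

\begin{theorem}[Local Commuting Projections]\label{thm:projection}
For every complex of finite type, there are linear projections $\pi^k$ of $L^1(\Omega;E^k)$ onto $V^k$ such that
\[
 D\pi^ku=\pi^{k+1}Du,\qquad u\in\calW^1E^k(\Omega,\Gamma).
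\]
For every $p\in[1,\infty]$ and every cell $T$, they satisfy
\begin{equation}\label{eq:bound}
 \|\pi^ku\|_{p,T,0}\le C\|u\|_{p,T,2}.
\end{equation}
If the complex is pure, then
\[
 \|\pi^ku\|_{L^p(T)}\le C\|u\|_{L^p(U_T^2)},
 \qquad
 \|\pi^ku\|_{L^p(\Omega)}\le C\|u\|_{L^p(\Omega)} .
\]
\end{theorem}

\begin{proof}
First let $V=V(\calT,\calU)$.
The operator $G':=G+WH$ maps $V^k$ into $V^{k-1}$.
By \eqref{eq:homotopy} and \eqref{eq:reg:homotopy},
\begin{equation}\label{eq:total}
 v-W\widetilde\Phi v=DG'v+G'Dv,\qquad v\in V .
\end{equation}
We define
\[
 \pi u:=W\widetilde\Phi u+DG'Ju+G'JDu .
\]
Lemma~\ref{lem:clement} shows that this is defined for every integrable $u$, and it lies in $V$.
For $v\in V$ we have $Jv=v$ and $JDv=Dv$, so $\pi v=v$ by \eqref{eq:total}.
For $u\in\calW^1E^k(\Omega,\Gamma)$ we use $DD=0$ and \eqref{eq:reg:commute} to get
\[
 D\pi u=W\delta\widetilde\Phi u+DG'JDu=\pi Du .
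\]
The operators $W$, $G$, and $D$ are cellwise and bounded.
Each of $\widetilde\Phi$, $H$, $J$, and $JD$ reaches across one layer of cells, with the bounds in \eqref{eq:reg:bounds} and Lemma~\ref{lem:clement}.
Hence $\|\pi u\|_{\infty,T,0}\le Ch_T^{-n}\|u\|_{1,T,2}$, and H\"older's inequality gives \eqref{eq:bound}.
For a reduced complex we take $R\pi$ in place of $\pi$.

In the pure case the factor $h_T^{w^k}$ cancels in \eqref{eq:bound}.
The global bound follows because the patches have bounded overlap.
\end{proof}

\begin{corollary}\label{cor:error}
Let $t\le s+1$ be an integer that is at least as large as every weight in $E^k$.
Let $u$ be $E^k$-valued with $u_j\in W^{t-w_j,p}(\Omega)$ for all $j$.
Assume that its derivatives of weighted order less than $t$ have zero trace on $\Gamma$.
Then, for every cell $T$, every component $i$, and every integer $0\le l\le t-w_i$,
\[
 |(u-\pi^ku)_i|_{W^{l,p}(T)}\le Ch_T^{t-w_i-l}\sum_j|u_j|_{W^{t-w_j,p}(U_T^3)} .
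\]
If the complex is pure, $s\ge m$, and $p<\infty$, then along every shape-regular sequence of triangulations with mesh size tending to zero we have $\pi u\to u$ in $L^p$ for all $u\in L^p(\Omega;E^k)$.
For $u\in\calW^pE^k(\Omega,\Gamma)$ we also have $D\pi u\to Du$ in $L^p$.
\end{corollary}

\begin{proof}
Suppose first that $U_T^2$ is disjoint from $\overline\Gamma$, and let $q\in\calP^k_s$.
By Lemma~\ref{lem:extension}, some element of $V^k(\calT,\calU)$ equals $q$ on $U_T^2$.
By locality and Theorem~\ref{thm:reduced}, it follows that $\pi q=q$ on $T$.
The patch $U_T^3$ consists of at most $C$ shape-regular cells connected through facets.
So the Bramble-Hilbert lemma~\cite{DS} gives $q\in\calP^k_{t-1}$ with
\[
 |u_j-q_j|_{W^{l,p}(U_T^3)}\le Ch_T^{t-w_j-l}|u_j|_{W^{t-w_j,p}(U_T^3)},
 \qquad 0\le l\le t-w_j .
\]
If instead $U_T^2$ meets $\overline\Gamma$, then $U_T^3$ contains a facet in $\calU$.
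The same estimate then holds with $q=0$, by Friedrichs' inequality.
In both cases, $u-\pi u=(u-q)-\pi(u-q)$ on $T$.
The first claim follows from \eqref{eq:bound} and an inverse inequality.

With $t=w^k+1$, this gives $\pi u\to u$ for smooth $u$ with compact support in $\Omega$.
Density and the uniform bound extend the convergence to $L^p$.
The last claim follows from $D\pi u=\pi Du$.
\end{proof}

\begin{remark}\label{rem:boundary}
For $\Gamma=\emptyset$, the estimate has the full order permitted by the local polynomial spaces.
For $\Gamma\ne\emptyset$, the members of $V$ vanish on $\Gamma$ to a higher order than the boundary condition requires.
This is why the corollary asks the same of $u$.
For solutions that satisfy only the boundary condition, we obtain convergence, but we do not claim the full order near $\Gamma$.
\end{remark}

\section{Necessity of Finite Type}\label{sec:necessity}

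We now drop the assumption of finite type and take $\Gamma=\emptyset$.
We assume only that the symbol $D^0(\xi)$ is injective for some $\xi\in\R^n$.
This holds for every elliptic complex.
It excludes truncations, such as the sequence formed by the curl and the divergence, which can be prolonged to the left.

\begin{theorem}\label{thm:necessity}
Suppose that $K$ is infinite-dimensional, and let $(\calT_j)$ be any sequence of triangulations of $\Omega$.
After almost every rotation of $\Omega$ and these triangulations, the following holds for every $r$.
There are no linear maps $\pi_j^0$ and $\pi_j^1$, with $\pi^0_j$ taking values in the functions that are piecewise in $\calP_r^0$ over $\calT_j$, such that
\[
 D\pi_j^0u=\pi_j^1Du
 \quad\text{and}\quad
 \pi_j^0u\to u\ \text{ in }L^2(\Omega;E^0)
\]
for all $u\in\calP^0$.
Here $D$ is understood in the sense of distributions.
\end{theorem}

\begin{proof}
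Some maximal minor $\chi(\xi)$ of $D^0(\xi)$ is a nonzero homogeneous polynomial.
After almost every rotation, $\chi$ is nonzero at the normals of all the countably many facets.
Let $v$ be piecewise in $\calP_r^0$ over $\calT_j$ with $Dv=0$.
Let $F$ be an interior facet, and let $q$ be the polynomial that equals $v$ on one side of $F$.
Near a point in the relative interior of $F$, the function $v-q$ vanishes on that side and satisfies $D(v-q)=0$.
By Cramer's rule, each of its components is annihilated by $\chi(\partial)$.
Since $F$ is noncharacteristic for $\chi(\partial)$, Holmgren's uniqueness theorem gives $v=q$ on both sides.
Hence $v$ is a single polynomial in $\calP_r^0$.

Now choose $u\in K\setminus\calP_r^0$.
Then $D\pi_j^0u=\pi^1_jDu=0$, so $\pi_j^0u\in\calP_r^0$ for all $j$.
These polynomials cannot converge to $u$.
\end{proof}

Together with Corollary~\ref{cor:error}, this shows that a pure elliptic resolution has convergent commuting finite element approximations of bounded degree, over all shape-regular triangulations of all Lipschitz polyhedra, if and only if it is of finite type.
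For example, the conformal Killing operator has such approximations for $n\ge3$.
It has none for $n=2$, where it is the Cauchy-Riemann operator.

\section{Applications}\label{sec:applications}

We conclude with consequences in the $L^2$ setting.
Let the complex be pure and of finite type.
Let $V_h$ be the complexes from Section~\ref{sec:projections}, with $s\ge m$, over a shape-regular family of triangulations with mesh size $h\to0$.
Let $\mathfrak H_h^k$ be the orthogonal complement of $DV_h^{k-1}$ in the kernel of $D$ on $V_h^k$.
The mixed method for the Hodge-Laplace equation seeks $(\sigma_h,u_h,q_h)\in V_h^{k-1}\times V_h^k\times\mathfrak H_h^k$ with
\[
 \langle\sigma_h,\tau\rangle=\langle u_h,D\tau\rangle,
 \qquad
 \langle D\sigma_h+q_h,v\rangle+\langle Du_h,Dv\rangle=\langle f,v\rangle,
 \qquad
 \langle u_h,q\rangle=0
\]
for all $(\tau,v,q)$ in the same space.

\begin{theorem}\label{thm:hodge}
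Assume that the operators of the complex $\calW^2E(\Omega,\Gamma)$ have closed range.
Then the discrete Poincar\'e inequalities and the inf-sup condition of the mixed method hold uniformly in $h$.
For every $f\in L^2(\Omega;E^k)$, the discrete solutions converge in the graph norms.
If there are no harmonic fields of degree $k$, then their error is at most a constant times the best approximation error.
If the intersection of the domains of $D$ and its adjoint embeds compactly into $L^2$, then the discrete solution operators converge in the operator norm of $L^2$, so that the eigenvalues converge without spurious modes.
\end{theorem}

\begin{proof}
Arnold, Falk, and Winther~\cite[Section~3]{AFW2} prove these statements for any closed Hilbert complex and any family of finite-dimensional subcomplexes with commuting projections that are uniformly bounded in $L^2$ and converge strongly to the identity.
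Theorem~\ref{thm:projection} and Corollary~\ref{cor:error} provide such projections.
\end{proof}

The assumptions on closed range and compactness concern only the continuous problem.
For $\Gamma=\emptyset$ they hold for the Hessian, elasticity, and divdiv complexes in every dimension, and for the conformal complexes in three dimensions~\cite{AH}.
We state two special cases of our results, both with $\Gamma=\emptyset$.

The elasticity complex in $\R^n$ begins with the symmetric gradient $\operatorname{def}$ and the linearized Riemann curvature $\Riem$.
Its first three weights are $0$, $1$, and $3$, and $m=n+1$.

\begin{theorem}
Let $n\ge2$ and $r\ge2^nn+1$.
The elasticity complex has a conforming subcomplex whose vector fields, symmetric tensors, and curvature tensors are piecewise polynomials of degrees $r$, $r-1$, and $r-3$.
There are local projections onto it, uniformly bounded in $L^2$, with $\pi^1\operatorname{def}=\operatorname{def}\pi^0$ and $\pi^2\Riem=\Riem\pi^1$.
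For every cell $T$,
\begin{align*}
 \|g-\pi^1g\|_{L^2(T)}&\le Ch_T^l\,|g|_{H^l(U_T^3)}, && 0\le l\le r,\\
 \|\Riem(g-\pi^1g)\|_{L^2(T)}&\le Ch_T^l\,|\Riem g|_{H^l(U_T^3)}, && 0\le l\le r-2,
\end{align*}
for all integers $l$ in these ranges and all symmetric $g\in L^2$ for which the right-hand side is defined.
\end{theorem}

The complex of the conformal Killing operator in $\R^3$ ends with the divergence of symmetric trace-free tensors, which occurs in the Einstein constraint equations.
Its weights are $0,1,4,5$, and $\dim K=10$.
Theorem~\ref{thm:reduced} with $s=5$ gives the following pair.

\begin{theorem}
Over every tetrahedral triangulation there are a divergence-conforming space $V^2$ of symmetric trace-free tensors and a space $V^3$ of vector fields with $\divergence V^2=V^3$.
The space $V^2$ has $20$ degrees of freedom per vertex and $10$ per facet.
The space $V^3$ has $3$ per vertex and $10$ per cell.
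There are local projections onto them, uniformly bounded in $L^2$, with $\divergence\pi^2=\pi^3\divergence$ and
\[
 \|\tau-\pi^2\tau\|_{L^2(T)}\le Ch_T^2|\tau|_{H^2(U_T^3)},
 \qquad
 \|\divergence(\tau-\pi^2\tau)\|_{L^2(T)}\le Ch_T|\divergence\tau|_{H^1(U_T^3)} .
\]
\end{theorem}

\end{document}
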